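\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Finite group actions on rationally connected varieties]
{Finite group actions on rationally connected varieties in zero and large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

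\begin{document}

\begin{abstract}
Let $X$ be a separably rationally connected variety of dimension $n$ over a field whose characteristic is zero or exceeds an explicit function of $n$. We prove that every finite subgroup of $\Bir(X)$ of order prime to the characteristic has an abelian subgroup whose index is at most an explicit function of $n$. In characteristic $p$ we also prove that $\Bir(X)$ is $p$-Jordan. In every dimension, this answers Serre's question on Cremona groups for all but finitely many characteristics. In characteristic zero it makes the theorem of Prokhorov--Shramov and Birkar effective. The proof uses neither the minimal model program nor the boundedness of Fano varieties.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result and context}
Many infinite dimensional transformation groups have finite subgroups which are hardly more complicated than groups of matrices. The standard test of this resemblance is the following theorem (see \cite[\S 36]{CR}).

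\begin{theorem}[Jordan]
Every finite subgroup of $\GL(n,\CC)$ has an abelian subgroup whose index is bounded in terms of $n$.
\end{theorem}

This paper is about its analogue for birational transformations. We call a variety over an algebraically closed field \emph{separably rationally connected} if it is birational to a normal projective variety whose smooth locus contains a very free rational curve. This includes smooth projective varieties which are separably rationally connected in the usual sense, and all rational or separably unirational varieties. In characteristic zero it means rationally connected. Put
$$d_n=(n+3)^{n2^{n+2}},\qquad C_n=2^{d_n^5},$$
and let $|G|_p$ denote the order of a Sylow $p$-subgroup of a finite group $G$.

\begin{theorem}
\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $0$ or $p>d_n$. Let $X$ be a separably rationally connected variety of dimension $n\geq1$ over $k$, and let $G\leq\Bir(X)$ be finite.
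\begin{enumerate}
\item If $|G|$ is invertible in $k$, then $G$ has an abelian subgroup, generated by $n$ elements, of index at most $C_n$.
\item In characteristic $p$, the group $G$ has an abelian subgroup of order prime to $p$, generated by $n$ elements, of index at most $C_n'|G|_p^3$. Here $C'_n$ depends only on $n$.
\end{enumerate}
\end{theorem}

For the Cremona group $\Cr_n(k)=\Bir(\PP^n_k)$ we obtain:

\begin{corollary}
\label{cor:Cremona}
Let $k$ be any field of characteristic $0$ or $p>d_n$. Every finite subgroup $G\leq\Cr_n(k)$ has a normal abelian subgroup $B$, generated by $n$ elements and of order invertible in $k$, such that $[G:B]\leq C_n^{n+3}$ if $|G|$ is invertible in $k$, and $[G:B]\leq (C'_n|G|_p^3)^{n+3}$ otherwise.
\end{corollary}

The proof takes place in positive characteristic, and its main tool is the Cartier operator. Characteristic zero follows by reduction modulo $p$. The classification of finite simple groups is not used.

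Following Popov \cite{Po}, a group is called Jordan if its finite subgroups have abelian subgroups of uniformly bounded index. Following Hu \cite{Hu}, it is called $p$-Jordan if there are $C,e$ such that each finite subgroup $G$ has a normal abelian subgroup of order prime to $p$ and of index at most $C|G|_p^e$.

Mundet i Riera \cite{M} proved the Jordan property for the diffeomorphism groups of acyclic manifolds, of homology spheres, and of compact manifolds with nonzero Euler characteristic. He deduced it for the automorphism groups of smooth real affine varieties with nonzero Euler characteristic. Those bounds depend on the homology of the space acted upon. For birational transformations the space on which a finite group acts regularly varies with the group, and its homology is not controlled.

Serre \cite[Theorem 5.3]{S} proved a Jordan theorem for the finite subgroups of $\Cr_2(k)$ of order invertible in $k$, over an arbitrary field $k$. He asked whether it extends to higher dimensions \cite[\S 6.1]{S}. In characteristic zero, Prokhorov and Shramov \cite{PS} derived a positive answer, for all rationally connected varieties, from the minimal model program and the boundedness of terminal Fano varieties. The latter was then proved by Birkar \cite{Bi}. That argument does not supply a value for the constant. Explicit bounds are known in dimensions $2$ \cite{S,Y} and $3$ \cite{PS3}, and for groups of prime power order in all dimensions \cite{Ha,Xu,KZ}. In positive characteristic, Chen and Shramov \cite{CS} proved that $\Cr_2(k)$ is $p$-Jordan.

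To our knowledge, no explicit bound for arbitrary finite subgroups of $\Cr_n(\CC)$ was known for $n\geq4$, and for $n\geq 3$ Serre's question was open in every positive characteristic.

\subsection{Fixed points and fibrations of bounded degree}
As in \cite{PS}, and as in the treatment of groups of prime power order in \cite[\S 5]{M}, abelian subgroups come from points with large stabilizer. Our points are valuations, and taking their centers gives the following effective form of the fixed point theorem of \cite{PS}.

\begin{theorem}
\label{thm:fixed}
Let $k$ and $X$ be as in Theorem \ref{thm:main}, with $X$ projective. Every finite subgroup of $\Aut(X)$ of order invertible in $k$ has an orbit in $X(k)$ with at most $C_n$ elements.
\end{theorem}

The next theorem is the geometric core of the paper. It takes the place of both the existence of Mori fiber spaces and the boundedness of their fibers.

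\begin{theorem}
\label{thm:fibration}
Let $k$ be algebraically closed of characteristic $p>d_n$. Let a finite group $G$ act on a normal projective variety $X$ of dimension $n\geq 1$ whose smooth locus contains a very free curve, and put $K=k(X)$. Then there exist a $G$-linearized Weil divisor $A$, whose sections define a generically finite rational map, and a $G$-stable field $k\subseteq F\subset K$ with $r=\trdeg(K/F)\geq1$, such that
$$[K:F(t_1/t_0,\dots,t_r/t_0)]\leq d_n$$
for all nonzero $t_0,\dots,t_r\in H^0(X,A)$ whose ratios $t_1/t_0,\dots,t_r/t_0$ are algebraically independent over $F$. In particular, $K/F$ is separable.
\end{theorem}

The divisor $A$ is obtained by the classical device of adding the canonical class repeatedly to an ample divisor. We stop as soon as the local positivity at general points becomes small. The fibers are then found as base loci of sections vanishing to high order at a general point.

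Several ingredients have precedents. In characteristic zero, it is known from work of Hwang--Keum \cite{HK} and Ambro--Ito \cite{AI} that small Seshadri constants at general points produce fibrations; see also McKernan \cite{McK} for Fano varieties. The differentiation argument of \cite{EKL}, which underlies \cite{HK,AI}, is not available in characteristic $p$. We replace it by a degree estimate for Frobenius roots, of the kind used in \cite{BMS,Bl}. What matters here is that for our divisor $A$ the constant in this estimate depends only on $n$. Lemma \ref{lemma:adjoint} is a variant of a result of Musta\c{t}\u{a} and Schwede \cite{MS}, and the proof of Lemma \ref{lemma:parameters} uses the idea of $F$-adjunction \cite{Sch}.

\subsection{Large vs.\ small characteristic}
We do not settle Serre's question for $p\leq d_n$. Apart from a use of $p>n$ in Lemma \ref{lemma:parameters}, the hypothesis on $p$ serves only to make field extensions of degree at most $d_n$ separable. This guarantees that the base of our fibration is again separably rationally connected, so that the construction can be repeated. In small characteristic there are inseparable Mori fibrations, such as the wild conic bundles of \cite{MoS}. We have made no attempt to optimize $d_n$ or $C_n$.

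\subsection{Contents and notation}
Section \ref{s:prelim} collects standard facts. In Section \ref{s:divisor} we construct the divisor $A$, and in Section \ref{s:base-loci} we prove Theorem \ref{thm:fibration}. Section \ref{s:valuations} produces valuations with large stabilizer. The remaining results are proved in Section \ref{s:proofs}.

Until Section \ref{s:proofs}, $k$ is algebraically closed of characteristic $p>0$. The letter $q$ always denotes a power of $p$. Varieties are irreducible, and a \emph{model} of a function field is a normal projective variety with that function field. Divisors are Weil divisors, $K_X$ is a canonical divisor, and $X_{\sm}$ is the smooth locus of $X$. A divisor $D$ is $G$-linearized if the sheaf $\cO_X(D)$ is. If $\fq$ is a prime of a regular ring, $\ord_{\fq}$ is the $\fq$-adic order in the localization at $\fq$.

\section{Preliminaries}
\label{s:prelim}

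\subsection{Finite linear groups}
Put $J(N)=(\sqrt{8N}+1)^{2N^2}$.

\begin{lemma}
\label{lemma:linear}
Let $\Gamma\leq\GL(N,k)$ be finite.
\begin{enumerate}
\item If $p\nmid|\Gamma|$, then $\Gamma$ has an abelian subgroup of index at most $J(N)$.
\item In general, $\Gamma$ has an abelian subgroup of order prime to $p$ and of index at most $J'(N)|\Gamma|_p^3$, where $J'(N)$ depends only on $N$.
\end{enumerate}
\end{lemma}

In case (1) the representation lifts to characteristic zero, and the bound is \cite[Theorem 36.14]{CR}. Statement (2) is due to Larsen and Pink \cite[Theorem 0.4]{LP}.

\subsection{Very free curves}
A morphism $c\colon\PP^1\to X_{\sm}$ is very free if $c^*T_{X_{\sm}}$ is ample. Given a dense open subset and a closed subset of codimension at least $2$, a general deformation of $c$ is very free, meets the former and avoids the latter \cite[II.3.5.4, II.3.7]{Ko}. We call a function field separably rationally connected if its models are.

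\begin{lemma}
\label{lemma:SRC}
Let $K/k$ be a separably rationally connected function field.
\begin{enumerate}
\item Every finite group $G\leq\Aut(K/k)$ acts regularly on a model of $K$ whose smooth locus contains a very free curve.
\item If $k\subsetneq F\subseteq K$ and $K/F$ is separable, then $F$ is separably rationally connected.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X$ be a model with a very free curve in $X_{\sm}$.

(1) Let $X'$ be the normalization of the closure of the image of the rational map $x\mapsto (gx)_{g\in G}$ from $X$ to $X^{|G|}$. Then $G$ acts on $X'$. The projection $X'\to X$ is an isomorphism over the complement of a closed subset of codimension at least $2$, which a very free curve can avoid.

(2) Let $B_0$ be a model of $F$. Only finitely many prime divisors $P\subset X$ have image of codimension at least $2$ in $B_0$. For each of them let $\kappa_P$ be the residue field of the restriction of $\ord_P$ to $F$. Since $\trdeg(k(P)/\kappa_P)\leq\trdeg(K/F)$, we have $\trdeg(\kappa_P/k)\geq\dim B_0-1$. Lift a transcendence basis of each $\kappa_P$ to $F$, and take a model $B\to B_0$ on which all these lifts are morphisms to $\PP^1$.

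Now every prime divisor of $X$ has image of codimension at most $1$ in $B$. Hence $X\dashrightarrow B$ restricts to a morphism $\phi\colon X^\circ\to B_{\sm}$, where $X^\circ\subseteq X_{\sm}$ has complement of codimension at least $2$. By separability, $d\phi$ is surjective on a dense open set. Take a very free curve $c$ in $X^\circ$ meeting this set. Then $(\phi c)^*T_{B_{\sm}}$ receives a generically surjective map from an ample bundle on $\PP^1$, so it is ample.
\end{proof}

\subsection{Frobenius coefficients and the Cartier operator}
Let $S$ be a domain which is free over its subring of $q$-th powers, with a given basis $(b_\alpha)$. Each $f\in S$ is uniquely of the form $\sum f_\alpha^qb_\alpha$. We call the $f_\alpha$ the \emph{$q$-coefficients} of $f$. For an ideal $I$, let $I^{[q]}$ be the ideal generated by the $q$-th powers of its elements. Then
\begin{equation}
\label{eq:coeff}
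f\in I^{[q]}\iff\text{all $q$-coefficients of $f$ lie in $I$.}
\end{equation}
The same holds in localizations of $S$, with the same basis. In a regular local ring of dimension $h$ with maximal ideal $\fm$, inspection of monomials gives
\begin{equation}
\label{eq:powers}
\fm^{h(q-1)+1}\subseteq\fm^{[q]}\subseteq\fm^q,\qquad
\fm^{(T+h)q}\subseteq(\fm^T)^{[q]}.
\end{equation}

Let $X$ be a normal variety of dimension $n$ and let $q=p^e$. We denote by $\mathcal C_q$ the $e$-th iterate of the Cartier operator on rational $n$-forms \cite[\S 1.3]{BK}. It is additive and independent of coordinates. If $u_1,\dots,u_n$ is a separating transcendence basis of $k(X)$ and $du=du_1\wedge\dots\wedge du_n$, then
\begin{equation}
\label{eq:Cartier}
\mathcal C_q\Big(g^q\prod u_i^{b_i-1}\,du\Big)=
\begin{cases}
g\prod u_i^{b_i/q-1}\,du&\text{if $q$ divides every $b_i$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
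Using local coordinates on $X_{\sm}$ one sees that, for any divisor $D$, the operator $\mathcal C_q$ maps $\cO_X(K_X+qD)$ to $\cO_X(K_X+D)$, and that it is onto on stalks at smooth points.

\subsection{Jets}
A divisor $D$ \emph{separates $s$-jets} at a smooth closed point $x$ if $H^0(X,D)$ surjects onto $\cO_X(D)\otimes\cO_{X,x}/\fm_x^{s+1}$. This is an open condition on $x$. If $D$ and $D'$ separate $s$-jets and $s'$-jets at $x$, then $D+D'$ separates $(s+s')$-jets at $x$.

For sections $s_0\neq 0,s_1,\dots,s_n$ of $D$, the Jacobian
$$s_0^{n+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_n/s_0)$$
is a regular section of $K_X+(n+1)D$. It is nonzero at $x$ if the $1$-jets of the $s_i$ at $x$ are linearly independent.

\section{An invariant divisor with small local positivity}
\label{s:divisor}

In this section and the next, $X$, $G$, $K$ and $p$ are as in Theorem \ref{thm:fibration}. Call a divisor $D$ \emph{large} if, for some $q$, the divisor $qD$ separates $(n+3)q$-jets at some smooth point.

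\begin{lemma}
\label{lemma:adjoint}
If $D$ is large, then $K_X+D$ separates $1$-jets at general points.
\end{lemma}
\begin{proof}
Suppose that $qD$ separates $(n+3)q$-jets at $x$. A Jacobian gives a section of $K_X+(n+1)qD$ which is nonzero at $x$. Let $a\geq(n+1)(n+3)$ be a power of $p$ and put $q'=aq$. Then $K_X+q'D$ separates jets at $x$ of order
$$(a-n-1)(n+3)q\geq(n+2)q'.$$
By (\ref{eq:powers}), its global sections surject onto its stalk at $x$ modulo $(\fm_x^2)^{[q']}$. Applying $\mathcal C_{q'}$, we find that the global sections of $K_X+D$ surject onto its stalk modulo $\fm_x^2$.
\end{proof}

\begin{lemma}
\label{lemma:A}
There is a $G$-linearized divisor $A$ such that
\begin{enumerate}
\item $A$ separates $1$-jets at general points;
\item $H^0(X,A-K_X)\neq0$;
\item $A$ is not large.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ be a $G$-linearized very ample divisor, and put $A_m=(n+3)H+mK_X$. These divisors are $G$-linearized, and $A_0$ is large. For $m\gg0$ the divisor $A_m$ has negative degree on a very free curve. Then no positive multiple of $A_m$ has a nonzero section, so $A_m$ is not large.

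Let $m\geq1$ be the first index for which $A_m$ is not large, and put $A=A_m$. By Lemma \ref{lemma:adjoint}, each of $A_1,\dots,A_m$ separates $1$-jets at general points, and so does $A_0$. This gives (1), and also (2) because $A-K_X=A_{m-1}$.
\end{proof}

Fix such an $A$. Choose $s_0,\dots,s_n\in H^0(X,A)$ with nonzero Jacobian $\omega$, and a nonzero $\tau\in H^0(X,A-K_X)$. Define
$$u_i=s_i/s_0,\qquad \Theta=\dv(s_0)+\dv(\omega)+\dv(\tau).$$
Then $\Theta$ is an effective divisor linearly equivalent to $(n+3)A$, and
\begin{equation}
\label{eq:poles}
\dv(u_i)\geq-\Theta,\qquad -(n+1)\Theta\leq\dv(du)\leq\Theta.
\end{equation}
For $j\geq0$ let $R_j=H^0(X,j\Theta)\subset K$. These spaces increase with $j$, and $R_iR_j\subseteq R_{i+j}$. We have $t/s_0\in R_1$ for every $t\in H^0(X,A)$.

The $u_i$ form a separating transcendence basis of $K$. We take $q$-coefficients with respect to the basis of monomials $u^a$ with $0\leq a_i<q$.

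\begin{lemma}
\label{lemma:gauge}
The ring $R=\bigcup_jR_j$ has fraction field $K$. For every $f\in R_j$:
\begin{enumerate}
\item the $q$-coefficients of $f$ lie in $R_{\lfloor j/q\rfloor+n+2}$;
\item the derivatives $\partial f/\partial u_i$ lie in $R_{j+n+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ring $R$ contains the integral closure of $k[u_1,\dots,u_n]$ in $K$, whose fraction field is $K$.

(1) Write $f=\sum f_a^qu^a$, and put $\eta=f\prod u_i^{q-1-a_i}\,du$. By (\ref{eq:Cartier}) we have $\mathcal C_q(\eta)=f_a\,du$, and by (\ref{eq:poles})
$$\dv(\eta)\geq-(j+1+nq)\Theta\geq-q(\lfloor j/q\rfloor+n+1)\Theta.$$
Hence $\dv(f_a\,du)\geq-(\lfloor j/q\rfloor+n+1)\Theta$. Now use $\dv(du)\leq\Theta$.

(2) The form $(\partial f/\partial u_i)\,du$ is obtained from $du$ by replacing $du_i$ with $df$. Let $\pi$ be a local equation for $\Theta$ on $X_{\sm}$. For regular $\varphi$ we have $d(\varphi/\pi^l)=\pi^{-l}(d\varphi-l\varphi\,d\pi/\pi)$, and $d\pi$ can occur only once in a wedge product. So this form has divisor at least $-(j+n)\Theta$. Again use $\dv(du)\leq\Theta$.
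\end{proof}

\section{Base loci at the generic point}
\label{s:base-loci}

Fix a nonempty $G$-invariant affine open set $U=\Spec\cO\subseteq X_{\sm}$ disjoint from $\Theta$. By (\ref{eq:poles}) the $u_i$ are \'etale coordinates on $U$.

For a field $\Lambda\supseteq k$, the ring $\cO_\Lambda=\cO\otimes_k\Lambda$ is a regular domain. We say that $f\in\cO_\Lambda$ has \emph{degree at most $j$} if $f\in R_j\otimes\Lambda$. If $(\lambda_b)$ is a basis of $\Lambda$ over $\Lambda^q$, then $(u^a\otimes\lambda_b)$ is a basis of $\cO_\Lambda$ over its $q$-th powers. With this basis the $q$-coefficients of $f\otimes\lambda$ are the $f_a\otimes\lambda'_b$, where $\lambda'_b$ are those of $\lambda$. So Lemma \ref{lemma:gauge}(1) holds in $\cO_\Lambda$.

For $x\in U(\Lambda)$ and an integer $T\geq1$, define
$$Y_T(x)\subseteq\Spec\cO_\Lambda$$
to be the common zero set of all $f\in R_{n+2}\otimes\Lambda$ with $\ord_xf\geq T$. It contains $x$, it increases with $T$, and its formation commutes with extensions of $\Lambda$.

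We write $L$ for a second copy of $K$, regarded as a field of constants, and $\xi\in U(L)$ for the tautological point. Its ideal $\fm_\xi$ is the kernel of the multiplication map $\cO\otimes L\to L$.

\subsection{Comparing orders of vanishing}

\begin{lemma}
\label{lemma:orders}
Let $x\in U(\Lambda)$ and let $\fq$ be any point of $Y_T(x)$, closed or not. Every nonzero $f\in\cO_\Lambda$ of degree at most $j$, where $j\geq1$, satisfies
$$\ord_xf\leq(T+n)\max(j,\ord_{\fq}f).$$
\end{lemma}
\begin{proof}
Let $\mu=\max(j,\ord_\fq f)$ and $N=\lfloor(q-1)/\mu\rfloor$. Then $f^N$ has degree less than $q$, so its $q$-coefficients have degree at most $n+2$. Also $\ord_\fq f^N<q$, so by (\ref{eq:coeff}) and (\ref{eq:powers}) one of these coefficients does not lie in $\fq$. Since $\fq\in Y_T(x)$, this coefficient has order less than $T$ at $x$. Using (\ref{eq:coeff}) and (\ref{eq:powers}) at $x$, we get $N\ord_xf<(T+n)q$. Let $q\to\infty$.
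\end{proof}

\begin{lemma}
\label{lemma:positive}
For $T_0=(n+3)^3$, the point $\xi$ is not isolated in $Y_{T_0}(\xi)$.
\end{lemma}
\begin{proof}
Let $S$ be the local ring at $\xi$, and let $I\subseteq\fm_\xi^{T_0}S$ be generated by the elements of degree at most $n+2$ and order at least $T_0$. Suppose that $\xi$ is isolated, so that $S/I$ is finite dimensional over $L$. The elements $u_i\otimes1-1\otimes u_i$ generate $\fm_\xi S$, so $S=R_{j_0}\otimes L+I$ for some $j_0$. By induction on $e$,
$$S=R_{j_0+(n+2)e}\otimes L+I^e.$$
Thus $(n+3)(j_0+(n+2)e)A$ separates $(eT_0-1)$-jets at the generic point of $X$, and hence at general closed points.

For large $q$, take the greatest $e$ with $(n+3)(j_0+(n+2)e)\leq q$. Multiplying by a power of $s_0$, we see that $qA$ separates $(eT_0-1)$-jets at general points. As $q\to\infty$, the ratio $(eT_0-1)/q$ tends to $(n+3)^2/(n+2)>n+3$. So $A$ is large, a contradiction.
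\end{proof}

\subsection{The degree of a component}
In this subsection $T\geq 1$ is arbitrary, and $\fp\subset\cO_L$ is the ideal of an irreducible component of $Y_T(\xi)$ which contains $\xi$ and has dimension $r\geq1$. Let $(S,\fm)$ be the local ring at $\fp$. It is regular of dimension $h=n-r$. Since $\fp\subseteq\fm_\xi$, its residue field $E$ contains both $K$ and $L$, and it is generated by them. Put $e_n=(2n^2)^{n-1}(n+2)$.

\begin{lemma}
\label{lemma:parameters}
The ring $S$ has a regular system of parameters consisting of elements of $\cO_L$ of degree at most $e_n$.
\end{lemma}
\begin{proof}
Suppose that $f_1,\dots,f_i$, with $0\leq i<h$, are part of a regular system of parameters and have degree at most $e$, where $e\geq n+2$. We will find a further parameter of degree at most $2n^2e$. Since $h\leq n-1$, this proves the lemma.

The ring $\bar S=S/(f_1,\dots,f_i)$ is regular of dimension $l=h-i$. We denote images in $\bar S$ by a bar. Choose $y_1,\dots,y_l$ completing $f_1,\dots,f_i$ to a regular system of parameters of $S$.

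\emph{First we find an element of order between $1$ and $l$ in $\bar S$.} The prime $\fp$ is minimal over an ideal generated in degree at most $n+2$. So there is $g\in\fp$ of degree at most $n+2$ with $\bar g\neq0$. Let $o=\ord\bar g\geq 1$, take $q>o$, and let $N$ be minimal such that $\bar g^N\in\bar\fm^{[q]}$. By (\ref{eq:powers}) we have $(N-1)o\leq l(q-1)$, and hence
$$N\leq nq,\qquad No<(l+1)q.$$
The element $P=(f_1\cdots f_i)^{q-1}g^N$ belongs to $\fm^{[q]}$. So its $q$-coefficients belong to $\fm$. By Lemma \ref{lemma:gauge} their degree is at most
$$ie+n(n+2)+n+2\leq2ne.$$
Suppose that they all belong to $(f_1,\dots,f_i)+\fm^{l+1}$. Then
$$P\in(f_1^q,\dots,f_i^q)+(y_1,\dots,y_l)^{(l+1)q}.$$
In the completion $E[[f_1,\dots,f_i,y_1,\dots,y_l]]$ of $S$, take the coefficient of the monomial $(f_1\cdots f_i)^{q-1}$. We get $\ord\bar g^N\geq(l+1)q$, which is false. So some $q$-coefficient $g'$ of $P$ satisfies $1\leq\ord\bar g'\leq l$.

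\emph{Next we lower the order by differentiating.} The ring $S$ is a localization of $\cO\otimes_k\cO$, and the elements $u_a\otimes1$ and $1\otimes u_a$ are \'etale coordinates over $k$. Let $\partial_1,\dots,\partial_{2n}$ be the corresponding derivations. They preserve $\cO_L$, and by Lemma \ref{lemma:gauge} they raise degrees by at most $n+1$.

As $k$ is perfect, the map $\fm/\fm^2\to\Omega_{S/k}\otimes E$ is injective. So $df_1,\dots,df_i,dy_1,\dots,dy_l$ are part of a basis of $\Omega_{S/k}$. In particular there is a set $I$ of $i$ indices for which $\det(\partial_bf_c)_{b\in I,\,c\leq i}$ is a unit. For $a\notin I$, let $D_a(\varphi)$ be the Jacobian determinant of $(f_1,\dots,f_i,\varphi)$ with respect to the indices $I\cup\{a\}$. The $D_a$ generate the $S$-module of $k$-derivations of $S$ which kill $f_1,\dots,f_i$. Each $D_a$ raises degrees by at most $i(e+n+1)+n+1\leq2ne$.

Suppose that $o'=\ord\bar g'\geq2$. There are derivations $\delta_1,\dots,\delta_l$ killing $f_1,\dots,f_i$ and dual to $y_1,\dots,y_l$. They act on the leading form of $\bar g'$ as the partial derivatives in the $y$'s. Since $o'\leq n<p$, Euler's identity shows that one of them lowers the order of $\bar g'$ by exactly one. No derivation lowers the order by more than one. Hence $\overline{D_ag'}$ has order $o'-1$ for some $a$.

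After at most $n-1$ such steps we reach an element of order $1$ in $\bar S$. Its degree is at most $2ne+(n-1)2ne=2n^2e$.
\end{proof}

\begin{lemma}
\label{lemma:degree}
Let $z_0,\dots,z_r\in R_1$ be nonzero, and assume that the ratios $z_1/z_0,\dots,z_r/z_0\in E$ are algebraically independent over $L$. Then
$$[E:L(z_1/z_0,\dots,z_r/z_0)]\leq\big((T+n)(e_n+1)\big)^n.$$
\end{lemma}
\begin{proof}
Let $E_0=L(z_1/z_0,\dots,z_r/z_0)$ and $d=[E:E_0]<\infty$. The subring $E_0[R]\subseteq E$ is a field containing $K$ and $L$, so it equals $E$. Hence $E$ has an $E_0$-basis $w_1,\dots,w_d$ contained in some $R_{j_0}$. Let $f_1,\dots,f_h$ be given by Lemma \ref{lemma:parameters}, and consider the elements
$$w_\alpha\, z_0^{\beta_0}\cdots z_r^{\beta_r}\,f_1^{\gamma_1}\cdots f_h^{\gamma_h}\in\cO_L,\qquad|\beta|=j,\quad|\gamma|\leq j.$$
They have degree at most $j_0+(e_n+1)j$.

The $w_\alpha z^\beta$ are linearly independent over $L$ in $E$, and the associated graded ring of $S$ is the polynomial ring over $E$ in $f_1,\dots,f_h$. So every nontrivial $L$-linear combination of our elements is nonzero and has order at most $j$ at $\fp$. By Lemma \ref{lemma:orders}, its order at $\xi$ is at most $M=(T+n)(j_0+(e_n+1)j)$. Thus our elements are linearly independent in $\cO_L/\fm_\xi^{M+1}$, and
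$$d\binom{j+r}{r}\binom{j+h}{h}\leq\binom{M+n}{n}.$$
Divide by $j^n$, let $j\to\infty$, and use $r!\,h!\leq n!$.
\end{proof}

\subsection{Components which form a fibration}
Let $\Omega$ be an algebraically closed extension of $k$ of infinite transcendence degree. Call $x\in U(\Omega)$ \emph{generic} if the corresponding map $\cO\to\Omega$ is injective. A generic point is an embedding $L\to\Omega$, and $Y_T(x)$ is the base change of $Y_T(\xi)$ along it. Any two generic points are conjugate under $\Aut(\Omega/k)$. We write $k_x$ for the algebraic closure of $k(x)$ in $\Omega$.

\begin{lemma}
\label{lemma:leaves}
There are integers $T,r\geq1$, with $T+n\leq(n+3)^{2^{n+1}}$, such that the following hold for every generic $x$.
\begin{enumerate}
\item $Y_T(x)$ has dimension $r$ at $x$, and it has exactly one $r$-dimensional irreducible component $Z(x)$ through $x$.
\item If $y$ is a generic point of $Z(x)$ over $k_x$, then $y$ is generic and $Z(y)=Z(x)$.
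\end{enumerate}
\end{lemma}
\begin{proof}
Put $T_0=(n+3)^3$ and $T_{i+1}=2T_i^2$. Let $r_i$ be the dimension of $Y_{T_i}(x)$ at $x$, which does not depend on the generic point $x$. By Lemma \ref{lemma:positive} we have $1\leq r_0\leq\dots\leq r_n\leq n$. So $r_i=r_{i+1}$ for some $i\leq n-1$. Take $T=T_i$ and $r=r_i$. Then
$$T+n\leq 2T=(2T_0)^{2^i}\leq(n+3)^{2^{n+1}}.$$
We claim that, for all $x,y,z\in U(\Omega)$,
\begin{equation}
\label{eq:compose}
y\in Y_T(x)\text{ and }z\in Y_T(y)\quad\Longrightarrow\quad z\in Y_{2T^2}(x).
\end{equation}
Indeed, let $f$ have degree at most $n+2$, with $f(z)\neq0$. Then $\ord_yf<T$, and Lemma \ref{lemma:orders} gives $\ord_xf\leq(T+n)T<2T^2$.

Let $x$ be generic, and let $Z$ be an $r$-dimensional component of $Y_T(x)$ through $x$. Let $y$ be a generic point of $Z$ over $k_x$. A function in $\cO$ which vanishes at $y$ vanishes at $x$, so $y$ is generic. Let $Z'$ be any $r$-dimensional component of $Y_T(y)$ through $y$, and let $z$ be a generic point of $Z'$ over the algebraic closure of $k(x,y)$.

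Let $W$ be the smallest closed set defined over $k_x$ which contains $z$. It is irreducible and contains $Z'$. So it contains $y$, and therefore it contains $Z$. By (\ref{eq:compose}) we have $W\subseteq Y_{2T^2}(x)$, and as $x\in W$ it follows that $\dim W\leq r$. Hence $Z=W=Z'$. This proves (1) for $y$, so by conjugation for all generic points, and it also proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:fibration}}
Take $T,r$ from Lemma \ref{lemma:leaves}. Since $e_n+1\leq(n+3)^{3n}\leq(n+3)^{2^{n+1}}$, the bound in Lemma \ref{lemma:degree} is at most $d_n$.

Let $\fp$ be the ideal of an $r$-dimensional component of $Y_T(\xi)$ through $\xi$, and let $E$ be its residue field. Let $x$ be generic. After base change along $x$, the components of the zero set of $\fp$ are $r$-dimensional components of $Y_T(x)$. They are conjugate over $L$, so they all pass through $x$. By Lemma \ref{lemma:leaves}(1), this zero set is $Z(x)$. In particular $\fp$ is unique.

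Some $r$ of the $u_i$ form a transcendence basis of $E/L$. By Lemma \ref{lemma:degree}, $E$ has degree at most $d_n<p$ over the field which they generate over $L$. So $E/L$ is separable. Consequently $\fp\otimes_L\Omega$ is radical, and it is the ideal of $Z(x)$.

Choose a $k$-basis $(v_\alpha)$ of $\cO$, and a subfamily $(v_\beta)_{\beta\in B}$ which is an $L$-basis of $\cO_L/\fp$. Write
$$v_\alpha\equiv\sum_{\beta\in B}v_\beta\otimes c_{\alpha\beta}\pmod\fp,\qquad c_{\alpha\beta}\in L,$$
and let $F\subseteq L=K$ be generated over $k$ by the $c_{\alpha\beta}$. This is the field of definition of $\fp$: the smallest subfield containing $k$ for which $\fp$ is spanned over $L$ by $\fp_F=\fp\cap(\cO\otimes F)$.

The diagonal action of $G$ on $\cO\otimes L$ preserves $\fm_\xi$. For $g\in G$, the divisor $g\Theta$ is linearly equivalent to $\Theta$ and disjoint from $U$. So $g(R_{n+2})$ is the product of $R_{n+2}$ with a unit of $\cO$. Hence $G$ preserves $Y_T(\xi)$. By uniqueness it preserves $\fp$, and therefore $F$ is $G$-stable.

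For generic $x$, the $v_\beta$ form a basis of the coordinate ring of $Z(x)$, and $v_\alpha=\sum c_{\alpha\beta}(x)v_\beta$ in that ring. Take $y$ as in Lemma \ref{lemma:leaves}(2). Then $c_{\alpha\beta}(y)=c_{\alpha\beta}(x)$. So the embedding $y\colon K\to\Omega$ maps $F$ into $k_x$, and
$$\trdeg(K/F)\geq\trdeg(k_x(y)/k_x)=r.$$
On the other hand, $(\cO\otimes F)/\fp_F$ is an $r$-dimensional domain of finite type over $F$. Multiplication maps it onto a subring of $K$ with fraction field $K$. By the last inequality this map is injective, and $\trdeg(K/F)=r$. It follows that $K\otimes_FL$ is a domain with fraction field $E$.

Now let $t_0,\dots,t_r$ be as in the theorem, and put $z_i=t_i/s_0\in R_1$. Their ratios remain algebraically independent over $L$ in $E$, and Lemma \ref{lemma:degree} gives
$$[K:F(t_1/t_0,\dots,t_r/t_0)]=[E:L(z_1/z_0,\dots,z_r/z_0)]\leq d_n.$$
The sections of $A$ define a generically finite map by Lemma \ref{lemma:A}(1). So such $t_i$ exist, and $K/F$ is separable because $d_n<p$.
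\qed

\section{Valuations with large stabilizer}
\label{s:valuations}

Let $H_1,\dots,H_s$ be globally generated line bundles with ample tensor product on a projective variety $X$ of dimension $m$. The intersection numbers $H_1^{a_1}\cdots H_s^{a_s}$ with $\sum a_i=m$ are nonnegative and not all zero. Among the nonzero ones, we call the one with lexicographically largest $(a_1,\dots,a_s)$ the \emph{leading degree}.

By a \emph{full valuation} of $k(X)$ we mean a valuation which is trivial on $k$, has residue field $k$, and has value group isomorphic to $\ZZ^m$.

\begin{lemma}
\label{lemma:flag}
Let a finite group $\Gamma$ act, not necessarily faithfully, on a normal projective variety $X$ of dimension $m\leq n$. Let $H_1,\dots,H_s$ as above be $\Gamma$-linearized, with leading degree at most $D$. Put $J=J'(D+n)$; if $p\nmid|\Gamma|$, one may take $J=J(D+n)$ instead. Then some subgroup $\Gamma'\leq\Gamma$ fixes a full valuation of $k(X)$ and satisfies
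$$[\Gamma:\Gamma']\leq(DJ)^m\big(|\Gamma|_p/|\Gamma'|_p\big)^3.$$
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Discarding trivial bundles, we may assume that the image $Y$ of the morphism defined by $H^0(X,H_1)$ has positive dimension.

Let $(r_1,\dots,r_s)$ be the exponent of the leading degree. The cycle $H_1^a$ is numerically zero for $a>\dim Y$. For $a=\dim Y$ it has positive degree with respect to the ample bundle $\bigotimes H_i$. So $r_1=\dim Y$. By the projection formula, $\deg Y$ divides the leading degree. Since $Y$ spans its projective space,
$$\dim H^0(X,H_1)\leq\deg Y+\dim Y\leq D+n.$$
Apply Lemma \ref{lemma:linear} to the image of $\Gamma$ in $\GL(H^0(X,H_1))$. We get a subgroup $\Gamma_1$ with $[\Gamma:\Gamma_1]\leq J(|\Gamma|_p/|\Gamma_1|_p)^3$ whose image is abelian. Let $t$ be a common eigenvector of $\Gamma_1$.

Write $\dv(t)=\sum m_jP_j$, with $P_j$ prime, and put
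$$\delta_j=H_1^{r_1-1}H_2^{r_2}\cdots H_s^{r_s}\cdot P_j\geq0.$$
Then $0<\sum m_j\delta_j\leq D$. Choose $P=P_j$ with $\delta_j>0$. The group $\Gamma_1$ permutes the components and preserves the numbers $\delta_j$. So the stabilizer $\Gamma_2$ of $P$ has index at most $D$ in $\Gamma_1$.

The pullbacks of the $H_i$ to the normalization of $P$ have leading degree $\delta_j\leq D$. Indeed, a lexicographically larger monomial which is positive on $P$ would, after multiplication by $H_1$, be positive on $X$. By induction, a subgroup $\Gamma'\leq\Gamma_2$ of index at most $(DJ)^{m-1}(|\Gamma_2|_p/|\Gamma'|_p)^3$ fixes a full valuation of $k(P)$.

Composing this valuation with $\ord_P$ gives a full valuation of $k(X)$ whose ring is $\Gamma'$-stable. A finite group acts trivially on a totally ordered group, so $\Gamma'$ fixes the valuation. Multiplying the three indices gives the bound.
\end{proof}

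\begin{lemma}
\label{lemma:tower}
Let $K/k$ be separably rationally connected of transcendence degree $n$, where $p>d_n$, and let $G\leq\Aut(K/k)$ be finite. Then $G$ acts on a model of $K$ which carries $G$-linearized globally generated line bundles with ample tensor product and leading degree at most $d_n^2$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lemma:SRC} and Theorem \ref{thm:fibration} repeatedly. We obtain $G$-stable fields
$$k=F_0\subset F_1\subset\dots\subset F_s=K$$
of transcendence degrees $0=n_0<n_1<\dots<n_s=n$. We also obtain $G$-modules $W_i$, namely the spaces $H^0(A)$ provided by the theorem for $F_i/F_{i-1}$. Put $r_i=n_i-n_{i-1}$.

The spaces $W_1,\dots,W_i$ define an equivariant generically finite map from $\Spec F_i$ to a product of $i$ projective spaces. Let $X_i$ be the normalization in $F_i$ of the closure of its image. There are equivariant morphisms $X_s\to\dots\to X_1\to X_0=\Spec k$. Let $H_i$ be the pullback of $\cO(1)$ from the $i$-th projective space. Then $H_1\otimes\dots\otimes H_i$ is ample on $X_i$.

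On $X_s$, the monomial $H_1^{a_1}\cdots H_s^{a_s}$ vanishes whenever $a_1+\dots+a_i>n_i$ for some $i$. This applies to every exponent lexicographically larger than $(r_1,\dots,r_s)$. By the projection formula,
$$H_1^{r_1}\cdots H_s^{r_s}=\delta_1\cdots\delta_s,$$
where $\delta_i>0$ is the degree of $H_i$ on the generic fiber of $X_i\to X_{i-1}$.

Choose $t_0,\dots,t_{r_i}\in W_i$ with no common zero on that fiber. They define a finite morphism from it to $\PP^{r_i}_{F_{i-1}}$, so
$$\delta_i=[F_i:F_{i-1}(t_1/t_0,\dots,t_{r_i}/t_0)]\leq d_{n_i}.$$
Hence the leading degree is at most $d_1d_2\cdots d_n\leq d_n^2$.
\end{proof}

The last lemma is a standard fact of ramification theory.

\begin{lemma}
\label{lemma:inertia}
Let $\trdeg(K/k)=n$. If a finite group $\Gamma\leq\Aut(K/k)$ fixes a full valuation $v$, then it has an abelian subgroup of index $|\Gamma|_p$ which is generated by $n$ elements.
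\end{lemma}
\begin{proof}
For $\gamma\in\Gamma$ and $f\in K^*$, the residue of $\gamma(f)/f$ depends only on $\gamma$ and $v(f)$, because $\Gamma$ acts trivially on the residue field. This defines a homomorphism $\Gamma\to\Hom(\ZZ^n,k^*)$. Its image is abelian, has order prime to $p$, and is generated by $n$ elements.

An element $\gamma$ of prime order different from $p$ has an eigenvector $f\in K^*$ with eigenvalue in $k^*\setminus\{1\}$, so it is not in the kernel. Thus the kernel is a normal Sylow $p$-subgroup. By the Schur--Zassenhaus theorem it has a complement.
\end{proof}

\section{Finite groups of birational transformations}
\label{s:proofs}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:fixed}}
Suppose first that $k$ has characteristic $p>d_n$. Put $d=d_n$ and $D=d^2$. By Lemmas \ref{lemma:tower} and \ref{lemma:flag}, a subgroup $G'\leq G$ of index at most $(DJ)^n(|G|_p/|G'|_p)^3$ fixes a full valuation $v$ of $k(X)$. By Lemma \ref{lemma:inertia}, $G$ has an abelian subgroup of order prime to $p$, generated by $n$ elements, of index at most $(DJ)^n|G|_p^3$. This proves Theorem \ref{thm:main}(2), with $C_n'=(DJ'(D+n))^n$.

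If $p\nmid|G|$ we take $J=J(D+n)\leq J(2d^2)\leq(5d)^{8d^4}$. Since $d\geq2^{16n}$, we have $9n\log_2(5d)\leq d$, and so
$$(DJ)^n\leq(5d)^{9nd^4}\leq2^{d^5}=C_n.$$
This proves Theorem \ref{thm:main}(1). If moreover $X$ is projective and $G\leq\Aut(X)$, the center of $v$ on $X$ is a closed point fixed by $G'$. This proves Theorem \ref{thm:fixed}.

Now let $k$ have characteristic zero. Regularizing the action as in Lemma \ref{lemma:SRC}(1) and taking an equivariant resolution of singularities, we may assume in both theorems that $X$ is smooth and projective and that $G\leq\Aut(X)$. Then $X$ contains a very free curve \cite[IV.3]{Ko}.

The variety, the action and the curve are defined over a finitely generated subring $\Lambda\subset k$. After inverting a nonzero element of $\Lambda$, we may assume that $d_n!\,|G|$ is invertible in $\Lambda$ and that every geometric fiber over $\Spec\Lambda$ has the following properties:
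\begin{itemize}
\item it is a smooth projective variety of dimension $n$ with a very free curve;
\item $G$ acts faithfully on it;
\item the subgroups of $G$ without fixed points on $X$ have no fixed points on it.
\end{itemize}
A geometric fiber over a closed point has characteristic $p>d_n$, with $p\nmid|G|$. Both theorems for $X$ follow from the corresponding statements for this fiber.
\qed

\subsection{Proof of Corollary \ref{cor:Cremona}}
We may replace $k$ by its algebraic closure. Let $B_0\leq G$ be the abelian subgroup given by Theorem \ref{thm:main}, and let $t=[G:B_0]$. By the Chermak--Delgado theorem \cite[Theorem 1.41]{I}, $G$ has a characteristic abelian subgroup $M$ with $[G:M]\leq t^2$.

Put $e=[M:M\cap B_0]\leq t$ and $B=\{g^e\mid g\in M\}$. Then $B$ is normal in $G$. It is contained in $B_0$, so it is generated by $n$ elements and its order is invertible in $k$. It contains the $e$-th powers of the elements of $M\cap B_0$, so $[M\cap B_0:B]\leq e^n$. Therefore $[G:B]\leq t^{n+3}$.
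\qed

\end{document}
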